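\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Membership and arithmeticity in $\SL(3,\Z)$]{Undecidability of membership and arithmeticity in $\SL(3,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F10, 20H05, 22E40}

\begin{abstract}
We prove that the subgroup membership problem for $\SL(3,\Z)$ is undecidable. More precisely, we give an algorithm that converts a Turing machine into a fixed number of matrices in $\SL(3,\Z)$. If the machine halts then these matrices generate $\SL(3,\Z)$. Otherwise they freely generate a thin group with the same congruence images. Hence there is no algorithm to test whether a finitely generated Zariski dense subgroup of $\SL(3,\Z)$ is arithmetic, or free, or to solve its orbit and stabilizer problems. In each case $3$ is the least degree in which the problem is undecidable.
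\end{abstract}

\maketitle

\section{Introduction}

Much of the computing with finitely generated linear groups over infinite fields takes place in congruence images (see the survey \cite{DF}). The method works very well for a subgroup of $\SL(n,\Z)$, $n>2$, that is known to be \emph{arithmetic}, i.e., of finite index. Detinko, Flannery, and Hulpke~\cite{DFH1,DFH2} compute the level of such a group, and from it solve the membership and orbit-stabilizer problems. They also test Zariski density, and construct the minimal arithmetic overgroup of a dense group $H$. However, congruence images cannot tell whether $H$ equals that overgroup or is \emph{thin}, i.e., of infinite index. Arithmeticity testing is thus a central problem of the subject~\cite{DF,KDK,Sarnak}. Once the overgroup is known, it reduces to testing membership in $H$.

The classical obstacle is Mihailova's theorem~\cite{Mihailova} that membership is undecidable in $F_2\times F_2$, hence in $\SL(4,\Z)$. The same source yields undecidability of the orbit problem~\cite{BMV} and of torsion-freeness~\cite{DR} in degree $4$. Breuillard and Kocharyan~\cite{BK} proved that the stabilizer problem is undecidable in degree $9$; see \cite{Carvalho} for related results in degree $4$. Yang and Zhang~\cite{YZ}, building on Kazachkov~\cite{Kazachkov}, recently proved that freeness is undecidable in degree $12$. All of these problems are decidable in the virtually free group $\SL(2,\Z)$. The group $\SL(3,\Z)$ does not contain $F_2\times F_2$, and little is known about its subgroups. Its membership problem is a long-standing open question (see, e.g., \cite{Dong}).

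This paper settles degree $3$. We show that no algorithm can distinguish generating sets of $\SL(3,\Z)$ from bases of free subgroups that surject onto $\SL(3,\Z/m\Z)$ for every $m$ (Theorem~\ref{Main}). So every problem mentioned above is undecidable for finitely generated subgroups of $\SL(3,\Z)$, the subgroup being part of the input.

The proof has two ingredients. First, $\SL(2,\Z)$ acts on $\Z^3=\mathrm{Sym}^2\Z^2$, and $w^{-1}$ sends the product $e\cdot we$ to $e\cdot w^{-1}e$. Thus an integer vector can store a word $w$, and can be made to reverse it. Both ends of the word become accessible, and this lets a fixed free group $G\leq \SL(3,\Z)$ operate a queue. If the computation halts then the input vector lies in the fixed plane of a transvection of $G$. Second, we adjoin a contragredient copy of $G$. It is placed so that this incidence makes two transvections generate a Heisenberg group, which forces finite index.

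The difficulty is to show that there are no relations when the computation does not halt. The two copies of $G$ are not in general position, and a certain sum of three terms has to be proved non-zero. We give these terms orders of magnitude $L^{i}$, $L^{j+1/3}$, $L^{l+2/3}$, for a large number $L$ and integers $i$, $j$, $l$. So norms must stay within a bounded factor of integer powers of $L$ throughout an infinite computation. They have a natural drift, which the simulated program is made to correct as it runs.

Several of our devices are borrowed. We use folded graphs~\cite{Stallings}, ping-pong~\cite{Tits72}, reversibility by means of a history tape~\cite{Bennett}, and real-time generation of sequences~\cite{FMR}. Testing a counter for zero by restricting an alphabet comes from $S$-machines~\cite{SBR}. Rules on arithmetic progressions are realized by paths in a labelled complex in \cite{Kazachkov} too. Forcing finite index with unipotent elements is a method of \cite{Venky}; see also \cite{LongReid}.

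Section~\ref{Section2} states the results and prepares the program to be simulated. In Section~\ref{Section3} we construct $G$. Section~\ref{Section4} estimates growth along a computation. In Section~\ref{Section5} we present the reduction and prove that it is correct.

\section{Decision problems in degree $3$}\label{Section2}

\subsection{Setup}
Write $\Gamma=\SL(3,\Z)$, and let $\Gamma_m$ be its principal congruence subgroup of level $m$. The elementary matrix with $m$ in position $(i,j)$ is $t_{ij}(m)$. `Dense' means Zariski dense. We rely on the following facts.
\begin{itemize}
\item[(A)] Each finite index subgroup of $\Gamma$ contains some $\Gamma_m$~\cite{BMS}.
\item[(B)] For $m\geq 1$, the $t_{ij}(m)$, $i\neq j$, generate a subgroup of finite index in $\Gamma$~\cite{Tits76}.
\item[(C)] A finitely generated absolutely irreducible subgroup $H$ of $\Gamma$ with a transvection is dense~\cite[Lemma~3.9]{DFH2}. By strong approximation there is then $m_0$ such that $\Gamma_{m_0}\leq \Gamma_mH$ for all $m$; see \cite[Section~3.3]{DFH2}.
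\end{itemize}
Turing machines are always run on empty input.

\subsection{Undecidability}
Our objective is the following theorem.

\begin{theorem}\label{Main}
There is an algorithm that accepts a Turing machine $\M$ and returns a tuple of elements of $\SL(3,\Z)$, of fixed length, such that the group $H$ generated by the tuple has these properties.
\begin{itemize}
\item[{\rm (i)}] If $\M$ halts then $H=\SL(3,\Z)$.
\item[{\rm (ii)}] If $\M$ does not halt then $H$ is free on the tuple, and no non-identity element of $H$ stabilizes the line spanned by $e_3=(0,0,1)^\top$.
\end{itemize}
In both cases $H$ is dense, $H$ surjects onto $\SL(3,\Z/m\Z)$ for all $m$, and the first generator is a transvection.
\end{theorem}

\begin{corollary}\label{Consequences}
Each of the following is undecidable for finite $S\subseteq \SL(3,\Z)$ and $H=\langle S\rangle$:
\begin{itemize}
\item[{\rm (a)}] whether $t_{12}(1)\in H$;
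\item[{\rm (b)}] whether $H=\SL(3,\Z)$, and whether $H$ is arithmetic;
\item[{\rm (c)}] whether $H$ is free on $S$, whether $H$ is free, and whether $H$ is torsion-free;
\item[{\rm (d)}] whether $-e_3\in He_3$, and whether $\mathrm{Stab}_H(e_3)$ is trivial.
\end{itemize}
\end{corollary}
\begin{proof}
Each question has opposite answers in the two cases of Theorem~\ref{Main}. Note that $t_{12}(1)$ fixes $e_3$, and that an arithmetic subgroup contains $\Z^2$.
\end{proof}

\subsection{A reversible program}
Fix $k$ and an even base $b$. A \emph{program} has finitely many states and instructions. A \emph{configuration} is $(q;n_1,\ldots,n_k)$, where $q$ is a state and the \emph{entries} $n_i$ are integers. An \emph{instruction} from $q$ to $q'$ is a rule
\begin{equation}\label{Instruction}
(q;\, am+r,n_2,\ldots,n_k)\mapsto (q';\, n_2,\ldots,n_k,a'm+r') \qquad (m\in\Z),
\end{equation}
where $0\leq r<a$, $0\leq r'<a'$, and the \emph{type} $(a,a')$ is $(1,1)$, $(1,b)$, or $(b,1)$. The program is \emph{reversible} if distinct instructions have disjoint domains and disjoint images. A real number is \emph{polynomial-time computable} if it can be found to within $2^{-p}$ in time polynomial in $p$.

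\begin{proposition}\label{Program}
There is a reversible program, with $k$ even and as large as desired, that has a start state entered by no instruction, a stop state left by no instruction, a $2$-colouring of states such that every instruction changes colour, a set of \emph{marked} instructions, and an associated integer $s$, for which the following holds.

Fix $T>0$ and a polynomial-time computable $\omega\in(0,1)$. From $\M$ we can compute a configuration in the start state and an integer $t_0\geq T$. Run the program from this configuration, beginning at time $t_0$, one instruction per unit of time. Then
\begin{itemize}
\item[{\rm (i)}] the run reaches the stop state if $\M$ halts, and is infinite otherwise;
\item[{\rm (ii)}] at time $t$, all entries are odd and lie in $[t^2,b^t]$;
\item[{\rm (iii)}] if the run is divided into \emph{periods} of $s$ instructions, then the number of instructions of each type in a period depends only on the program, and the number of marked instructions in the first $J$ periods is within $7$ of $J\omega$.
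\end{itemize}
\end{proposition}
\begin{proof}
We begin with a sequence of bits. Let $p_0$ be large. For $p\geq p_0$ compute an integer $m_p$ within $1$ of $4^p\omega/3$, and write $m_{p+1}-m_p=2^pi+i'$ with $0\leq i,i'<2^p$. For $0\leq j\leq 2^p$, let $u(j)$ be the binary word of length $2^p$ whose prefix of each length $l$ has $\lfloor lj/2^p\rfloor$ ones. Obtain $U_p$ from $u(i')$ by substituting $u(i)$ for $0$ and $u(i+1)$ for $1$. Then $U_p$ has length $4^p$ and contains $m_{p+1}-m_p$ ones. Its prefix of length $l$ contains $l(m_{p+1}-m_p)/4^p$ ones, with error at most $3$. Hence the prefix of length $J$ of $U_{p_0}U_{p_0+1}\cdots$ contains $J\omega$ ones, with error at most $7$. Given $m_p$ and $m_{p+1}$, a multitape Turing machine computes $U_p$ in time $O(4^p)$, using unary counters for the three words $u(j)$.

Next consider machines with finitely many stacks. In one \emph{move} such a machine pushes, pops, or keeps each stack as dictated by its state; the next state depends also on the symbols popped. These machines simulate multitape Turing machines in linear time. Ours has two banks of stacks, and works in epochs $p=p_0,p_0+1,\ldots$ of $D4^p$ moves, for a constant $D$.

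At the start of epoch $p$, one bank holds $U_p$, $p$, and descriptions of $\M$ and of the algorithm for $\omega$. During the epoch the machine pops one bit of $U_p$ in every $D$ moves. Meanwhile it pushes two symbols, never to be removed, on each stack of the other bank. Above these it copies the data, computes $U_{p+1}$, and simulates $p$ steps of $\M$, stopping if $\M$ halts. Then the banks exchange roles. The simulations of $\M$ and of the algorithm for $\omega$ take fewer than $4^p$ moves once $p_0$ exceeds a bound computable from $\M$. So $D$ and the machine are independent of $\M$ and $\omega$. We start with $p_0+2$ permanent symbols at the bottom of each stack. Then all heights exceed $p$ throughout epoch $p$.

Finally we convert this machine to a program. Give each stack a companion. Add stacks that are only ever pushed, to adjust $k$, and a last stack for the history. These new stacks also start at height $p_0+2$. Code symbols by odd digits in an even base $b\geq 64$, and regard a stack as an integer whose least significant digit is the top. The three types of instruction are keep, push, and pop.

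A move is simulated by four rounds of $k$ instructions. Each original stack does its operation in the first round and keeps in the others. Its companion pushes twice, and then does the two operations that the original did not do in the first round. The history stack keeps three times, and then pushes a digit naming the state at the start of the move and the symbols popped. We mark this last instruction if a bit $1$ of $U_p$ was popped. Within a move the states remember everything since its start, so each is entered by just one instruction. Instructions merge only at the end of a move, where they push different history digits. Instructions that leave the same state pop different digits. Thus the program is reversible. Use a separate copy of the initial state as start state, and colour states by the parity of their position within a move.

Now (i) and (iii) hold with $s=4kD$. Put $t_0=4^{p_0+1}$, which bounds the initial heights. At time $t$ in epoch $p$, all heights lie between $p+1$ and $t$, and $t\leq (4+2s)4^p$. Since $b^p\geq 64^p$, (ii) holds for $p_0$ large.
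\end{proof}

\section{A free group that runs the program}\label{Section3}

Fix the program of Proposition~\ref{Program}, with $k$ large enough for Lemma~\ref{Turn} below, and put $K=2^k$. Let $L$ be an even power of $1+\sqrt2$.

\emph{Constants implied by $O$, $\lesssim$, and $\asymp$ are independent of $L$, of $\M$, and of the paths under discussion.} We take $L$ sufficiently large in terms of these constants. We write $F\asymp L^{\Z+c}$ if $F\asymp L^{i+c}$ for some $i\in\Z$. Quantities of orders $L^{\Z}$, $L^{\Z+1/3}$, and $L^{\Z+2/3}$ are then never comparable with each other.

\subsection{Letters and connectors}
Let $e,f$ be the standard basis of $\R^2$, and let $[x,y]$ be the determinant of $x,y\in \R^2$. Identify $\R^3$ with $\mathrm{Sym}^2\R^2$ through the basis $e^2,ef,f^2$. We use the Euclidean norm induced from $\R^2\otimes\R^2$, so $|x^2|=|x|^2$ and $|xy|\asymp|x||y|$. Define a representation $\rho$ of $\SL(2,\R)$ and covectors $\phi_x$ by
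\[
\rho(w)(yz)=(wy)(wz),\qquad \phi_x(yz)=[x,y][x,z].
\]
Any three $\phi_x$ with the $x$ in distinct directions are independent. If $\|w\|>1$, let $x(w)$ be a unit vector along the major axis of the image under $w$ of the unit circle. (Signs of such vectors are immaterial.) Singular value decomposition gives
\begin{equation}\label{SVD}
\rho(w^{-1})X=\|w\|^2\phi_{x(w)}(X)\,x(w^{-1})^2+O(|X|).
\end{equation}

Let $A$ be the positive power of $\left(\begin{smallmatrix}2&1\\1&0\end{smallmatrix}\right)$ with eigenvalues $L^{\pm2}$, and let $\bar A$ be its conjugate by $\mathrm{diag}(1,-1)$. For $P\in\{A,\bar A\}$, $\bar P$ denotes the other one. The \emph{letters} are $A^{\pm1}$, $\bar A^{\pm1}$. They are symmetric matrices. The four vectors $x(Q)$, $Q$ a letter, are their unit eigenvectors; we call these the \emph{axes}. The axes do not depend on $L$, and make angles $\pm\pi/8$, $\pm3\pi/8$ with $e$. Each axis of $A$ has inner product $\pm 1/\sqrt2$ with each axis of $\bar A$.

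Let $w$ be a freely reduced word in the letters, of length $\ell(w)\geq1$, with at most $k+1$ syllables. For a letter $Q$ and $n\geq 1$, $L^{-2n}Q^n$ is within $L^{-4n}$ of the orthogonal projection onto $x(Q)$. Therefore
\begin{equation}\label{Words}
\|w\|\asymp|we|\asymp L^{2\ell(w)},
\end{equation}
and both $x(w)$ and $we$ are within angle $O(L^{-4})$ of $x(Q)$, where $Q$ is the first letter of $w$.

Let $P\in\{A,\bar A\}$ and $x_\pm=x(P^{\pm1})$. For $\eps\in\{0,\pm1\}$ and $j\in\Z$, define $h=h_P(\eps,j)$ by
\begin{equation}\label{Connector}
\phi_eh=\phi_e,\qquad
\phi_{x_\pm}h=L^{\mp2\eps}\phi_{x_\pm}+jKL^{\mp\eps}[e,x_\pm]^{-2}\phi_e .
\end{equation}

\begin{lemma}\label{Integral}
The matrix $h=h_P(\eps,j)$ lies in $\Gamma$, its inverse is $h_P(-\eps,-j)$, and $h(ey)=e\cdot P^\eps y$ for $y\in\R^2$. Furthermore $h_P(0,j)X=X+jK\phi_e(X)\,ez_P$, where $z_P\in\Z^2\setminus\{0\}$ is independent of $L$ and $k$.
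\end{lemma}
\begin{proof}
The inverse, the action on $e\R^2=\ker\phi_e$, and $\det h=1$ are immediate from \eqref{Connector}. Write $h(f^2)=f^2+ez$. If $x_\pm$ is proportional to $(\tau,1)$, then \eqref{Connector} reads
\[
z_1-\tau z_2=(L^{\mp2\eps}-1)\tau^2+jKL^{\mp\eps}(1+\tau^2)^2 .
\]
These two equations are Galois conjugate, with right-hand sides in $\Z[\sqrt2]=\Z+\Z\tau$. So $z\in\Z^2$. Putting $\eps=0$ gives the last claim.
\end{proof}

Fix a finite symmetric generating set $E$ of $\Gamma$ such that $\phi_x(g(yz))\neq0$ for all $g\in E$ and all axes $x,y,z$. This is possible: the conditions on $g$ and $g^{-1}$ define a non-empty Zariski open set, and each element of the dense group $\Gamma$ is a product of two elements of $\Gamma$ in that set. A \emph{connector} is $h_P(-1,1)^{\pm1}$, or $h_P(0,j)$ with $j\neq0$, or an element of $E$. Its norm is $\asymp L^2$, $|j|$, or $1$, respectively.

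For axes $y$, $z$, say that $X$ is \emph{near} $yz$ if some scalar multiple $X'$ satisfies
\[
|X'-yz|\leq L^{-1/2},\qquad |\phi_y(X')|,\ |\phi_z(X')|\leq L^{-3/2}.
\]

\begin{lemma}\label{Turn}
For each connector $h$ and axes $x,y,z$ there is $i\in\{0,1,3\}$ such that
$|\phi_x(hX)|\asymp L^{-i}\|h\||X|$
for all $X$ near $yz$. If $h=h_P(0,j)$ then $i=0$. The estimate persists if $x$ is moved by $O(L^{-4})$.
\end{lemma}
\begin{proof}
Assume that $X=X'$. Then $|X|$ and $|\phi_e(X)|$ are bounded above and below by absolute constants. The case $h\in E$ is clear. If $h=h_P(0,j)$ then
\[
\phi_x(hX)=\phi_x(X)+jK\phi_x(ez_P)\phi_e(X).
\]
Here $\phi_x(ez_P)\neq0$ because $x$ has irrational slope. So the second term is at least twice the first in absolute value once $k$ exceeds an absolute constant, as we assume.

Let $h=h_P(1,-1)$; for its inverse, interchange $x_+$ and $x_-$. By \eqref{Connector}, $|\phi_e(hX)|\asymp 1$ and $|\phi_{x_+}(hX)|\asymp L^{-1}$. Also $|\phi_{x_-}(hX)|\asymp L$ if $x_-\in\{y,z\}$, and $|\phi_{x_-}(hX)|\asymp L^2$ otherwise. If $x$ is an axis of $\bar P$ then $\phi_x$ is a fixed combination of these three covectors with non-zero coefficients, so $|\phi_x(hX)|\asymp|\phi_{x_-}(hX)|$. The last assertion holds because $i\leq3$.
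\end{proof}

\subsection{Contraction along paths}
We consider graphs whose oriented edges carry matrices in $\Gamma$, reverse edges carrying inverse matrices. A path and the product of its matrices (first edge acting first) are denoted by the same symbol. A path is \emph{reduced} if it does not backtrack. Some edges are \emph{letter edges}: an edge that \emph{spells} the letter $Q$ has matrix $\rho(Q^{-1})$, and its reverse spells $Q^{-1}$. The graph is \emph{admissible} if
\begin{itemize}
\item the letter edges leaving any vertex spell distinct letters;
\item each maximal run of other edges in a reduced path, lying between two letter edges, has a connector as its matrix.
\end{itemize}
A \emph{step} is a letter edge together with the connector preceding it, if there is one. The number of steps in $\gamma$ is $\ell(\gamma)$.

\begin{lemma}\label{Contraction}
Let $\gamma$ be a reduced path in an admissible graph, whose first and last edges spell $Q$ and $Q'^{-1}$ respectively.
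\begin{itemize}
\item[{\rm (i)}] If $X\neq 0$ and $|\phi_{x(Q)}(X)|\gtrsim L^{-3}|X|$, then $\gamma X$ is near $x(Q')^2$, and every step multiplies the norm of the current image of $X$ by at least $L^{1/2}$.
\item[{\rm (ii)}] If $\xi\neq0$ is a covector with $|\xi(x(Q')^2)|\gtrsim|\xi|$, then
$\xi\gamma=\kappa\big(\phi_{x(Q)}+O(L^{-7/2})\big)$ for some $\kappa\neq0$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $x=x(Q)$ and $y=x(Q^{-1})$. On the basis $y^2,xy,x^2$ we have $\rho(Q^{-1})=\mathrm{diag}(L^4,1,L^{-4})$, and $\phi_x$ is the first coordinate. So $\rho(Q^{-1})X$ has norm $\gtrsim L|X|$ and is proportional to $y^2+O(L^{-1})xy+O(L^{-5})x^2$. Hence it is near $y^2$.

Any vector near $y^2$ satisfies the hypothesis of (i) on arrival at the next letter edge, with a uniform constant. If a connector intervenes then this is Lemma~\ref{Turn}. If not, it holds because the next letter is not $Q^{-1}$. Induction proves (i).

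Let $\gamma'$ be $\gamma$ without its first edge, and put $\xi'=\xi\gamma'$. We have shown that $\gamma'$ maps vectors near $y^2$ to vectors near $x(Q')^2$, on which $\xi$ does not vanish. Thus $\xi'(y^2+c_1xy+c_2x^2)\neq0$ whenever $|c_1|\leq L^{-1/2}$ and $|c_2|\leq L^{-3/2}$. It follows that $|\xi'(xy)|\leq L^{1/2}|\xi'(y^2)|$ and $|\xi'(x^2)|\leq L^{3/2}|\xi'(y^2)|$. This gives (ii), with $\kappa=L^4\xi'(y^2)$.
\end{proof}

\subsection{The graph of the program}\label{Graph}

\subsubsection{}
For $P\in\{A,\bar A\}$ we work with words
\begin{equation}\label{Shape}
w=P^\alpha\bar P^{n_2}P^{n_3}\cdots\bar P^{n_k}P^\beta ,
\end{equation}
where the \emph{inner} exponents $n_i$ are odd and the \emph{outer} exponents $\alpha$, $\beta$ are arbitrary integers. A \emph{reader} for $P$ has vertices $1,\ldots,k$. For $2\leq i\leq k$ there is a directed cycle of length two through $i-1$ and $i$; both its edges spell $\bar P$ if $i$ is even, and $P$ if $i$ is odd. There is also a loop spelling $P$ at each of the vertices $1$ and $k$, the left and right \emph{ports}. The word \eqref{Shape} is spelled by a unique path from the left port, and this path ends at the right port. Its effect is
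\[
e\cdot we\ \mapsto\ \rho(w^{-1})(e\cdot we)=e\cdot w^{-1}e .
\]

An \emph{arrow} for $P$ consists of four readers in series, traversed alternately from left to right and from right to left. They are joined port to port by three edges with matrix $h_P(0,1)$. So an arrow begins and ends at left ports. There are five kinds of arrow, obtained by the modifications below. By Lemma~\ref{Integral}, reading through an arrow sends $e\cdot we$ to $e\cdot w'e$, where $w'$ has the same inner exponents as $w$, and outer exponents as shown.
\begin{center}
\begin{tabular}{|l|l|l|}
\multicolumn{1}{c}{Kind}&\multicolumn{1}{c}{Modification}&\multicolumn{1}{c}{Result}\\
\hline
idle & none & $(\alpha,\beta)$\\
front & second connector is $h_P(-1,1)$ & $(\alpha-1,\beta)$\\
back & first connector is $h_P(-1,1)$ & $(\alpha,\beta+1)$\\
entry & no right loops; second connector is $h_P(0,j_I)$ & $(\alpha,\beta)$ if $\beta=0$\\
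exit & no left loops & $(\alpha,\beta)$ if $\alpha=0$\\
\hline
\end{tabular}
\end{center}
An entry or exit arrow cannot be read through, in either direction, unless its condition holds. The integer $j_I$ is specified below.

\subsubsection{}
Use the colouring to assign $P_q\in\{A,\bar A\}$ to each state $q$, with $\bar A$ for the start state. The configuration $(q;n_1,\ldots,n_k)$ is represented by the word \eqref{Shape} with $P=P_q$, $\alpha=n_1$, and $\beta=0$.

We connect arrows at \emph{nodes}. For each state $q$ take nodes $q^-$, $q^+$, and an idle arrow for $P_q$ from $q^-$ to $q^+$. For each instruction $I$ as in \eqref{Instruction} take a \emph{gadget} of arrows for $P_q$, consisting of
\begin{itemize}
\item a chain from $q^+$ to a new node $c_I$: an entry arrow, $r$ front arrows, and $b-r$ idle arrows;
\item a cycle at $c_I$: $a$ front arrows and $a'$ back arrows;
\item a chain from $c_I$ to $q'^-$: $r'$ back arrows, $b-r'$ idle arrows, and an exit arrow.
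\end{itemize}
Passage through the gadget, with $m$ circuits of the cycle, changes $(n_1,0)$ to $(n_1-am-r,\ a'm+r')$. It is therefore possible exactly when $I$ applies, and then produces the word of the next configuration.

At each node we give the arrow ends distinct integer \emph{labels}. We join the corresponding ports by a tree of edges, so that passage from label $i$ to label $j$ has matrix $h_P(0,j-i)$. Here $P=P_q$ at $q^\pm$ and inside the gadgets that leave $q$. At a node of degree two inside a gadget, the incoming and outgoing ends have labels $0$ and $1$. The same holds for the ends of the cycle at $c_I$, where the two chains have labels $2$ and $3$. At $q^\pm$ the idle arrow of $q$ has label $0$, and the other ends have labels $1,2,\ldots$.

If the gadget of $I$ has label $i$ at $q^+$ and label $i'$ at $q'^-$, then we put
\begin{equation}\label{jI}
j_I=2Z/(ii')\ \text{ if $I$ is marked},\qquad j_I=Z/(ii')\ \text{ otherwise}.
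\end{equation}
Here $Z\asymp L$ is a common multiple of all the products $ii'$, to be chosen in Proposition~\ref{Sizes}.

We add a \emph{start arrow}: a front arrow for $A$, ending at $q^-$ for the start state $q$. In its first reader the left loop is replaced by an edge spelling $A$ from a new vertex $o$ to the left port $o'$. We also add a \emph{stop loop}, with matrix $h_{P_q}(0,1)$, at the single port of $q^+$ for the stop state $q$. Let $\calg_0$ be the component of $o$. It is admissible, and contains the stop loop because some machines halt.

\subsection{Congruence images}
Let $G_0\leq\Gamma$ be the group of matrices of closed paths in $\calg_0$ at $o$. It contains a conjugate of the absolutely irreducible group $\rho(\langle A^2,\bar A^2\rangle)$, and a transvection from the stop loop. So $G_0$ is dense. Take $m_0$ as in (C), and $n\geq 1$ such that $A^n\equiv\bar A^n\equiv1$ mod $m_0$.

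Attach at $o'$ a path spelling $A^{n|E|}$. At every $n$th vertex of this path after $o'$, attach a cycle that spells $\bar A^n$, crosses an edge with matrix $g$, and spells $\bar A^n$ again. We use each $g\in E$ once. Call the added part the \emph{appendage}, and the whole graph $\calg$. It is still admissible.

Let $G$ be the group of matrices of closed paths in $\calg$ at $o$. Modulo $m_0$ it contains a conjugate of $E$. Hence
\begin{equation}\label{Surjects}
\Gamma_mG=\Gamma\quad\text{for all }m\geq1 .
\end{equation}
Choose a spanning tree of $\calg$, and let $S_G$ be the tuple of matrices of the resulting free basis of $\pi_1(\calg,o)$, with the transvection from the stop loop first. This tuple does not depend on $\M$.

Since $o$ has degree one, each non-trivial reduced closed path at $o$ begins by spelling $A$ and ends by spelling $A^{-1}$.

\section{Growth along a computation}\label{Section4}

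\subsection{Tracking paths}
Given $\M$, let $n_1,\ldots,n_k$ be the initial entries from Proposition~\ref{Program}; the parameters $T$ and $\omega$ are fixed below. Put
\[
w_0=A\bar A^{n_1}A^{n_2}\cdots A^{n_k},\qquad v_1=e\cdot w_0e,\quad v_2=f^2,\quad v_3=e\cdot w_0f .
\]
Then $v_1,v_2,v_3$ is a basis of $\Z^3$, and $v_2=e_3$.

A reduced path $\gamma$ from $o$ is \emph{tracking} if it has the following form. It spells $w_0$, crosses a connector, spells $w_1$, crosses a connector, and so on, ending with a non-empty prefix $w'$ of some $w_m=w'w''$. Here each connector is some $h_P(\eps,j)$, and the word following $w_i$ is the reduced form of $P^\eps w_i^{-1}$. We call $w_m$ the \emph{current word}. By Lemma~\ref{Integral},
\begin{equation}\label{State}
\gamma v_1=(w'^{-1}e)(w''e).
\end{equation}
The run of the program determines a path, the \emph{trunk}, whose initial segments (in whole steps) are tracking. If $\M$ halts then the trunk ends at the vertex of the stop loop.

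\emph{For the rest of this section $\M$ does not halt.}

\begin{lemma}\label{Tree}
There is an integer $C\geq1$, depending only on the program, such that the following hold.
\begin{itemize}
\item[{\rm (i)}] No tracking path returns to $o$, reaches the stop loop, or enters the appendage.
\item[{\rm (ii)}] After leaving the trunk, a tracking path stays in one gadget. Apart from portions with at most $C$ connectors in total, it runs around the cycle in a fixed direction.
\item[{\rm (iii)}] If two tracking paths each cross more than $C$ connectors after they separate, then their common part crosses at most $C$ connectors off the trunk.
\end{itemize}
\end{lemma}
\begin{proof}
Since $n_1$ is odd, spelling $w_0$ neither returns to $o$ nor enters the appendage. Once inside an arrow, a tracking path has no choice, and either reads through it or is blocked. At a node it passes to a different arrow end. In particular it goes around a cycle in just one direction, and each circuit changes both outer exponents. So a path that enters a gadget cannot leave by the same end.

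It can leave by the other end only by applying the instruction or its inverse. By reversibility, the only instructions that apply at a configuration of the run, forwards or backwards, are the next one and the one just performed. Using the latter would require backtracking. Hence a path that leaves the trunk stays in one gadget, and it is blocked at the end of any chain that it takes from $c_I$. This gives (i) and (ii).

Off the trunk, two tracking paths can separate only at $c_I$. If they arrive there along the cycle, then one of them must take a chain. This gives (iii).
\end{proof}

We fix $T=1000C$. The \emph{time} of a tracking path is the time of the last configuration whose idle arrow it has entered, or $t_0$ if there is none. At time $t$ the inner exponents are at least $t^2$. In particular, all the words $w_i$ have length at least $T$. Consecutive lengths differ by at most $1$.

\subsection{Orders of magnitude}
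For a non-empty reduced path $\gamma$ from $o$, consisting of whole steps, put
\[
S(\gamma)=|\gamma v_1|,\qquad R(\gamma)=|\gamma v_2|,\qquad F(\gamma)=R(\gamma)/S(\gamma).
\]
Then $S(\gamma)\gtrsim1$ by integrality. Lemma~\ref{Contraction}~(i) applies to $v_2$, so each step multiplies $R$ by at least $L^{1/2}$.

Let $\gamma$ be tracking, with current word $w$. Then $S(\gamma)\asymp L^{2\ell(w)}$ by \eqref{Words} and \eqref{State}, and each step multiplies $R$ by at most $L^7$. A stretch of $l$ steps contains at most $1+l/T$ connectors. Therefore, if a tracking path $\gamma'$ extends $\gamma$ by $l$ steps,
\begin{equation}\label{Rough}
L^{l/4-3}\leq F(\gamma')/F(\gamma)\leq L^{8l+3}.
\end{equation}
Comparison with the first edge shows that $F\geq L^{-2\ell(w_0)}$ on tracking paths. We need much finer information about $R$.

\begin{proposition}\label{Sizes}
We can choose $Z$ and $\omega$, independently of $\M$, so that there is a real function $d$ on tracking paths with $R(\gamma)\exp(-d(\gamma))\asymp L^{\Z}$ and the following properties.
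\begin{itemize}
\item[{\rm (i)}] If $\gamma'$ extends $\gamma$ and has $m$ more connectors, then $|d(\gamma')-d(\gamma)|\lesssim1+m$.
\item[{\rm (ii)}] If $\gamma$ has time $t$ and crosses $m$ connectors off the trunk, then $|d(\gamma)|\lesssim1+m2^{-t^2}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $Y_i$ be the image of $v_2$ when $w_i$ has been spelled. Then $|Y_0|\asymp L^{4\ell(w_0)}$. Let $h=h_P(\eps,j)$ be the connector after $w_i$, and let $t$ be the time at which it is reached. By \eqref{SVD} and Lemmas~\ref{Turn} and \ref{Contraction}, the direction of $Y_i$ is within $O(L^3\|w_i\|^{-2})$ of $x(w_i^{-1})^2$, and
\begin{equation}\label{Ratio}
\frac{|Y_{i+1}|}{|Y_i|}=\|w_{i+1}\|^2\cdot\big|\phi_{x(w_{i+1})}\big(h\,x(w_i^{-1})^2\big)\big|\cdot\big(1+O(2^{-t^2})\big).
\end{equation}

Consider the first factor. Let $w=w_{i+1}^{\pm1}$ have the form \eqref{Shape}, and replace its inner syllables by multiples of projections. Adjacent axes have inner product $\pm1/\sqrt2$, and $|P^\alpha y|^2=(L^{4\alpha}+L^{-4\alpha})/2$ for an axis $y$ of $\bar P$. Thus
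\begin{equation}\label{First}
\|w\|^2=K^{-1}L^{4\ell(w)}\exp\big(\psi(\alpha)+\psi(\beta)+O(2^{-t^2})\big),
\end{equation}
where $\psi(n)=\log(1+L^{-8|n|})$.

For the second factor write $w_i^{-1}=P^n\bar P^{n'}\cdots$ with $|n'|\geq t^2$. Here $n=\alpha$ at a left port and $n=-\beta$ at a right port, except that at a node $q^-$ it is an entry of the configuration, hence at least $t^2$. Let $y_n$ be a unit vector along $P^nx(\bar P^{n'})$. Up to $O(L^{-4t^2})$ we have $x(w_i^{-1})=y_n$ and $x(w_{i+1})=y_{n+\eps}$.

Each $y_n$ is within $O(L^{-4})$ of an axis, so Lemma~\ref{Turn} gives the order of $\phi_{y_{n+\eps}}(hy_n^2)$. If $|n|\geq2$ then both vectors are within $O(L^{4-4|n|})$ of the same axis $x_\pm$ of $P$. In that case this number equals
\[
\phi_{x_\pm}(hx_\pm^2)=jKL^{\mp\eps}
\]
with relative error $O(L^{7-4|n|})$. Put $j^*=|j|/L$ for the connectors in \eqref{jI} and their inverses, and $j^*=|j|$ for the others; so $j^*\asymp 1$. Then the second factor in \eqref{Ratio} is an integer power of $L$ times
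\begin{equation}\label{Second}
Kj^*\exp\big(\chi(n)+O(2^{-t^2})\big),\qquad\text{where }\ |\chi(n)|\lesssim2^{-|n|}.
\end{equation}
The function $\chi$ depends on $\eps$, $j$, and the sign of $n'$. It does not depend on $P$, by the symmetry $\mathrm{diag}(1,-1)$.

The factors $K$ in \eqref{First} and \eqref{Second} cancel. Define $d(\gamma)$ to be the sum, over the completely spelled words $w_1,w_2,\ldots$ of $\gamma$, of the resulting terms
\begin{equation}\label{Term}
\log j^*+\psi(\alpha)+\psi(\beta)+\chi(n)+O(2^{-t^2}).
\end{equation}
A final incomplete word contributes a factor $\asymp L^\Z$ to $R$, by \eqref{SVD}, \eqref{Words}, and Lemma~\ref{Turn}. So $R\exp(-d)\asymp L^{\Z}$. Each term \eqref{Term} is bounded, which proves (i).

Around a cycle every $j^*$ is $1$, and each value of $\alpha$ or $\beta$ occurs a bounded number of times. So the $\psi$ and $\chi$ terms there have bounded sum. By Lemma~\ref{Tree}~(ii), it only remains to make $d$ bounded on the trunk.

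Consider the part of the trunk that performs an instruction $I$ at time $t$, from the idle arrow of $q$ through the node $q'^-$. It has $O(b^t)$ connectors. By \eqref{jI}, the terms $\log j^*$ add up to an absolute constant plus $\log(Z/L)$, with an extra $\log2$ if $I$ is marked.

Before the cycle we have $\alpha\geq t^2/2$, so the $\psi$ and $\chi$ terms in $\alpha$ from there are negligible. The others, read backwards from the exit, are the initial terms of an infinite series that depends only on the type of $I$. Indeed, the last chain has fixed length, $\alpha=0$ on it, and back and idle arrows have the same connectors at left ports. In the same way the terms in $\beta$, read forwards from the entry, depend only on the type until the cycle is left, by which point $\beta\geq t^2/2$. Neither series involves $Z$, and both converge geometrically. So $I$ contributes
\[
\theta_{a,a'}+\log(Z/L)+O(b^t2^{-t^2/2}),
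\]
plus $\log2$ if it is marked, where $\theta_{a,a'}=O(1)$ depends only on the type and on $L$. The terms of the series are logarithms of explicit elements of $\Q(\sqrt2)$, of bit size linear in the index. Hence $\theta_{a,a'}$ is polynomial-time computable.

By Proposition~\ref{Program}~(iii), the sum $\theta=O(1)$ of the $\theta_{a,a'}$ over a period is the same for all periods and all inputs. Since $L$ is large, we can choose a common multiple $Z\asymp L$ of the products $ii'$ such that
\[
\omega:=-\frac{\theta+s\log(Z/L)}{\log2}\in\Big(\frac13,\frac23\Big).
\]
This number is polynomial-time computable, and we use it in Proposition~\ref{Program}. There is no circularity, because $\omega$ affects only the initial configuration and not the program. If the first $J$ periods have $J'$ marked instructions then they contribute $(J'-J\omega)\log2+O(1)=O(1)$. The start arrow and an incomplete period also contribute $O(1)$.
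\end{proof}

\subsection{Leaving the computation}
Let $\eta_1,\eta_2,\eta_3$ be the basis dual to $v_1,v_2,v_3$. Then $|\eta_i|\lesssim\|w_0\|$. Also $\eta_3(f^2)=0$ and $\eta_3(ey)=[w_0e,y]$, so $|\eta_3|\asymp\|w_0\|$.

Put $X_0=x(A)^2$. This is proportional to $e\cdot(\tau^2,2\tau)+f^2$ with $\tau=1+\sqrt2$, while $w_0e$ has direction close to $(\tau,1)$. Hence
$|\eta_3(X_0)|\geq3c\,|\eta_3|$
for an absolute constant $c\in(0,\frac13]$. Define a set of covectors
\[
\U=\{\xi\neq0\ :\ |\xi(X_0)|\geq c\,|\xi|\}.
\]
These definitions and estimates apply equally when $\M$ halts.

\begin{lemma}\label{Exit}
Let $\gamma$ be a non-trivial reduced closed path at $o$, and let $\mu$ be its longest tracking initial segment. If $\xi\in\U$ and $\phi=\xi\gamma$, then $\phi(v_2)\neq0$ and
\[
|\phi(v_1)/\phi(v_2)|\asymp L^i/F(\mu)\quad\text{for an integer $i$ with $|i|\leq5$.}
\]
\end{lemma}
\begin{proof}
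The path $\mu$ contains the first edge, and $\mu\neq\gamma$ by Lemma~\ref{Tree}~(i). Let the next step consist of $h$ (a connector, or $1$) and an edge spelling $Q$. Put $x=x(Q)$. Lemma~\ref{Contraction}~(ii) gives
\[
\phi=\kappa\big(\phi_x+O(L^{-7/2})\big)h\mu .
\]
As $\mu$ does not reach the stop loop, $\|h\|$ is of order $1$, $L$, or $L^2$. The vector $\mu v_2$ is near the square of an axis, and that axis is not $x$ if there is no connector. So $|\phi_x(h\mu v_2)|\asymp L^{-i}\|h\|R(\mu)$ with $0\leq i\leq3$.

For $v_1$ we use \eqref{State}. There are three cases.
\begin{itemize}
\item There is no connector. Then $Q$ is not the first letter of $w'^{-1}$, because $\gamma$ is reduced. It is not the first letter of $w''$, by maximality of $\mu$. So $|\phi_x(\mu v_1)|\asymp S(\mu)$. This holds also if $w''$ is empty.
\item There is a connector, and $w''$ is not empty. Then $\mu v_1$ is near a product of two axes, and Lemma~\ref{Turn} applies.
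\item There is a connector, and $w''$ is empty. Then $h\mu v_1=e\cdot we$, where $w$ is the next word. By maximality $w$ does not begin with $Q$. So $|\phi_x(h\mu v_1)|\asymp|h\mu v_1|\asymp L^{i'}S(\mu)$ with $i'\in\{0,\pm2\}$.
\end{itemize}
In all cases $|\phi_x(X)|\gtrsim L^{-3}|X|$ for $X=h\mu v_1$ and $X=h\mu v_2$. So the term $O(L^{-7/2})$ is negligible, and the lemma follows on dividing.
\end{proof}

\section{Adjoining a dual copy}\label{Section5}

\subsection{The reduction}
Put
\[
N=\lceil L^{40C\ell(w_0)+1/3}\rceil,\qquad N'=\lceil L^{40C\ell(w_0)+2/3}\rceil .
\]
For a covector $\phi$ write $\phi_i=\phi(v_i)$. Define a linear map $B$ from covectors to vectors by
\begin{equation}\label{Form}
\phi(B\phi')=\phi_2\phi'_3-\phi_3\phi'_2+\phi_1\phi'_1+N\phi_1\phi'_2+N'\phi_2\phi'_1 .
\end{equation}
With respect to the bases $\eta_i$ and $v_i$,
\[
B=\begin{pmatrix}1&N&0\\N'&0&1\\0&-1&0\end{pmatrix},\qquad
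B^{-1}=\begin{pmatrix}1&0&N\\0&0&-1\\-N'&1&-NN'\end{pmatrix}.
\]
So $g\mapsto g^*=B(g^\top)^{-1}B^{-1}$ is an automorphism of $\Gamma$, where $g^\top\xi=\xi g$. The algorithm of Theorem~\ref{Main} is as follows.

\vspace{10pt}

${\tt HaltOrFree}(\M)$

\vspace{5pt}

Input: a Turing machine $\M$.

Output: a tuple of $2|S_G|$ matrices in $\SL(3,\Z)$.

\begin{itemize}
\item[] Compute the initial configuration of Proposition~\ref{Program}.
\item[] Compute $w_0$, $N$, $N'$, and $B$.
\item[] Return the matrices $g$, followed by the matrices $g^*$, for $g$ in $S_G$.
\end{itemize}

\vspace{5pt}

The output generates $H=\langle G,G^*\rangle$. The last sentence of Theorem~\ref{Main} holds by the construction of $G$.

Let $\V$ be the set of vectors $X$ such that $\xi(X)\neq0$ for all $\xi\in\U$. It contains every vector near $X_0$. It contains no multiple of $v_2$, since $\eta_3\in\U$.

\begin{lemma}\label{Return}
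If $X\in\V$ or $X=v_2$, then $B^{-1}X\in\U$.
\end{lemma}
\begin{proof}
We have $B^{-1}v_2=\eta_3$. Let $X\in\V$. The sine of the angle between $X$ and $X_0$ is less than $c$: otherwise the component of $X_0$ orthogonal to $X$ would give an element of $\U$ vanishing on $X$. Hence $|\eta_3(X)|\geq c\,|\eta_3||X|$. Now
\[
B^{-1}X=-NN'\eta_3(X)\,\eta_3+O\big(N'\|w_0\|^2|X|\big),
\]
so $B^{-1}X$ is within angle $O(1/N)$ of the line through $\eta_3$.
\end{proof}

\subsection{The halting case}

\begin{proposition}\label{Halting}
If $\M$ halts then $H=\SL(3,\Z)$.
\end{proposition}
\begin{proof}
Let $\gamma$ be the trunk. The stop loop gives an element $u=\gamma^{-1}h_P(0,1)\gamma$ of $G$. By Lemma~\ref{Integral},
\[
uY=Y+\phi(Y)X,\qquad\text{where }\ \phi=\phi_e\gamma,\quad X=K\gamma^{-1}(ez_P).
\]
Clearly $\phi(X)=0$. Lemma~\ref{Contraction}~(i) for the reverse of $\gamma$ shows that $X$ is near $X_0$, so $X\in\V$. By \eqref{State}, $\gamma v_1\in e\R^2$. Thus $\phi(v_1)=0$, and then $\phi(B\phi)=0$ by \eqref{Form}.

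The element $u'=(u^*)^{-1}$ of $H$ is given by
\[
u'Y=Y+\phi'(Y)X',\qquad\text{where }\ X'=B\phi,\quad\phi'(Y)=(B^{-1}Y)(X).
\]
We have $\phi(X')=\phi'(X')=0$. Moreover $\phi'(X)\neq0$ by Lemma~\ref{Return}. Extend $X',X$ to a rational basis by a vector $X''$ with $\phi(X'')=1$ and $\phi'(X'')=0$. In this basis $u'=t_{12}(\phi'(X))$ and $u=t_{23}(1)$. So $H$ contains a power of each element of the rational unipotent group of a flag.

Since $H$ is dense, one of its elements moves this flag to an opposite flag. In a rational basis adapted to both flags, $H$ contains all $t_{ij}(m)$, $i\neq j$, for some $m\geq1$. A rational conjugate of $\Gamma$ is commensurable with $\Gamma$, so $H$ has finite index by (B). Then $H=\Gamma$ by (A) and \eqref{Surjects}.
\end{proof}

\subsection{The non-halting case}

\begin{proposition}\label{NonVanishing}
Suppose that $\M$ does not halt. Let $\gamma$, $\gamma'$ be non-trivial reduced closed paths at $o$, let $\xi,\xi'\in\U$, and put $\phi=\xi\gamma$, $\phi'=\xi'\gamma'$. Then $\phi(B\phi')\neq0$.
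\end{proposition}
\begin{proof}
Let $\mu$, $\mu'$ be the longest tracking initial segments of $\gamma$, $\gamma'$. Put $\sigma=\phi_1/\phi_2$ and $\sigma'=\phi'_1/\phi'_2$; their sizes are given by Lemma~\ref{Exit}. Let $\lambda$ be the longest common initial segment of $\gamma$ and $\gamma'$ consisting of whole steps. Write $R=R(\lambda)$ and $S=S(\lambda)$. We first reduce \eqref{Form} to three terms.

If $\lambda\neq\gamma$ then, by Lemma~\ref{Contraction}~(ii),
\begin{equation}\label{Local}
\phi\lambda^{-1}=\kappa\big(\phi_x+O(L^{-7/2})\big)h,
\end{equation}
where $h$ and the axis $x$ belong to the next step of $\gamma$. As in Lemma~\ref{Exit}, this gives
\begin{equation}\label{Amplitude}
|\phi\lambda^{-1}|\,R\lesssim L^3|\phi_2| .
\end{equation}
If $\lambda=\gamma$ then \eqref{Amplitude} holds because $\lambda v_2$ is near $X_0$. The same applies to $\phi'$.

Next we claim that
\begin{equation}\label{Wedge}
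|\lambda v_2\wedge\lambda v_3|\lesssim SR .
\end{equation}
By Lemma~\ref{Contraction}~(i), the reverse of $\lambda$ maps each member $X$ of a suitable basis to a vector near $X_0$. The basis depends only on the axis of the first edge of the reverse path. Since $|\eta_1|\lesssim|\eta_3|$, we get $|\eta_1(\lambda^{-1}X)|\lesssim|\eta_3(\lambda^{-1}X)|$. Hence $|\eta_1\lambda^{-1}|\lesssim|\eta_3\lambda^{-1}|$. As $\det\lambda=1$, these two norms are of orders $|\lambda v_2\wedge\lambda v_3|$ and $|\lambda v_1\wedge\lambda v_2|\leq SR$ respectively. This proves \eqref{Wedge}.

Define a covector $\nu$ by $\nu(X)=\langle\lambda v_1,\lambda X\rangle/S^2$. Then $\nu_1=1$ and $|\nu\lambda^{-1}|=1/S$. Let $\Delta$ be the determinant with rows $(\nu_i)$, $(\phi_i)$, $(\phi'_i)$:
\[
\Delta=(\phi_2\phi'_3-\phi_3\phi'_2)-\phi_1(\nu_2\phi'_3-\nu_3\phi'_2)+\phi'_1(\nu_2\phi_3-\nu_3\phi_2).
\]
By \eqref{Amplitude} and \eqref{Wedge},
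\[
|\nu_2\phi_3-\nu_3\phi_2|\leq|\nu\lambda^{-1}|\,|\phi\lambda^{-1}|\,|\lambda v_2\wedge\lambda v_3|\lesssim L^3|\phi_2|,
\]
and likewise for $\phi'$. Putting $\delta=\Delta/(\phi_2\phi'_2)$, we obtain
\[
\frac{\phi(B\phi')}{\phi_2\phi'_2}=\delta+\big(N+\sigma'+O(L^3)\big)\sigma+\big(N'+O(L^3)\big)\sigma' .
\]
Here $|\sigma'|\lesssim L^{2\ell(w_0)+5}$, which is negligible beside $N$. Suppose that $\phi(B\phi')=0$. Then
\begin{equation}\label{Tie}
\text{the two largest of }\ |\delta|,\ \ N|\sigma|,\ \ N'|\sigma'|\ \text{ are comparable.}
\end{equation}
We will contradict this. Up to a fixed factor, $\Delta$ is the determinant of $\nu\lambda^{-1}$, $\phi\lambda^{-1}$, $\phi'\lambda^{-1}$. So \eqref{Amplitude} gives
\begin{equation}\label{Delta}
|\delta|\lesssim L^6/(SR^2)\lesssim L^6/R^2 .
\end{equation}

\emph{Case 1: $\lambda$ is not tracking.} Then $\mu=\mu'$ is an initial segment of $\lambda$, so $F(\mu)\lesssim R$. By \eqref{Delta} and Lemma~\ref{Exit}, $|\delta|\lesssim L^{11}|\sigma|$, which is negligible beside $N|\sigma|$. Thus $N|\sigma|\asymp N'|\sigma'|$. But $|\sigma/\sigma'|\asymp L^\Z$ and $N'/N\asymp L^{1/3}$, a contradiction.

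\emph{Case 2: $\lambda$ is tracking, and one of $\mu$, $\mu'$ has at most $C$ connectors beyond $\lambda$.} Say it is $\mu$; the other possibility is treated in the same way. Let $l\geq T$ be the length of the current word of $\lambda$. Then $\mu$ extends $\lambda$ by at most $(C+1)(l+C)\leq4Cl$ steps. Also $l\leq\ell(w_0)+\ell(\lambda)/T$ and $R\geq L^{\ell(\lambda)/2}$. By \eqref{Rough},
\[
F(\mu)\leq L^{32Cl+3}F(\lambda)\lesssim L^{32C\ell(w_0)+3}R^2 .
\]
Hence $|\delta|\lesssim L^{32C\ell(w_0)+14}|\sigma|$, which is again negligible beside $N|\sigma|$. So $N|\sigma|\asymp N'|\sigma'|$, and $F(\mu')\leq L^{11}F(\mu)$.

By \eqref{Rough}, $\mu'$ now extends $\lambda$ by at most $130Cl$ steps. Each of the next $300C$ words has length at least $l/2$, so $\mu'$ has at most $300C$ connectors beyond $\lambda$. Proposition~\ref{Sizes}~(i) yields $d(\mu)-d(\mu')=O(1)$. Therefore $F(\mu)/F(\mu')\asymp L^\Z$, and we have the same contradiction as in Case~1.

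\emph{Case 3: $\lambda$ is tracking, and both $\mu$ and $\mu'$ have more than $C$ connectors beyond $\lambda$.} Then the two paths separate at a node. Their next steps have connectors $h_P(0,j)$ and $h_P(0,j')$, with $j\neq j'$ both bounded. They spell the same letter, the first letter of the word $w$ for which $\lambda v_1=e\cdot we$. So \eqref{Local} becomes
\[
\phi\lambda^{-1}=\kappa\big(\phi_x+jK\phi_x(ez_P)\,\phi_e+O(L^{-7/2})\big),
\]
and similarly for $\phi'$, with $\kappa'$, $j'$, and the same $x$. The common kernel of $\phi_x$ and $\phi_e$ is spanned by $ex$, which is within angle $O(L^{-4})$ of $\lambda v_1$. Hence $|\Delta|\asymp|\kappa\kappa'|/S$. By Lemma~\ref{Turn}, $|\phi_2|\asymp|\kappa|R$ and $|\phi'_2|\asymp|\kappa'|R$. Thus
\[
|\delta|\asymp1/(SR^2).
\]
Lemma~\ref{Tree}~(iii) and Proposition~\ref{Sizes}~(ii) give $d(\lambda)=O(1)$. Consequently $|\delta|\asymp L^\Z$.

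Let $t$ be the time of $\lambda$. This path has at most $C$ connectors off the trunk, and the instruction performed at time $t'$ takes $O(b^{2t'})$ steps. So $\ell(\lambda)\lesssim b^{2t}$. Also $\ell(w_0)\lesssim b^t$, and therefore $\log_L(NSR^2)\lesssim b^{2t}$.

Suppose that $N|\sigma|$ is one of the two largest terms in \eqref{Tie}. Then $N|\sigma|\gtrsim|\delta|$, so $F(\mu)\lesssim L^5NSR^2$. By \eqref{Rough}, $\ell(\mu)\lesssim b^{2t}$. The time of $\mu$ is at least $t$. Proposition~\ref{Sizes}~(ii) now gives
\[
|d(\mu)|\lesssim1+b^{2t}2^{-t^2}\lesssim1 .
\]
Hence $N|\sigma|\asymp L^{\Z+1/3}$. In the same way, if $N'|\sigma'|$ is one of the two largest terms then $N'|\sigma'|\asymp L^{\Z+2/3}$. So the two largest terms are not comparable, contrary to \eqref{Tie}.
\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{Main}]
Part (i) is Proposition~\ref{Halting}. Suppose that $\M$ does not halt. Let $\gamma$, $\gamma'$ be non-trivial reduced closed paths at $o$, and let $X\in\V\cup\{v_2\}$. By Lemma~\ref{Return}, $\xi'=B^{-1}X\in\U$. Put
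\[
X'=(\gamma'^{-1})^*X=B(\xi'\gamma').
\]
We have three facts.
\begin{itemize}
\item $\gamma v_2\in\V$, by Lemma~\ref{Exit}.
\item $\gamma X'\in\V$, by Proposition~\ref{NonVanishing}.
\item $X'\notin\R v_2$. Otherwise $\xi'\gamma'$ would be a multiple of $B^{-1}v_2=\eta_3$, and so would vanish on $v_2$, contrary to Lemma~\ref{Exit}.
\end{itemize}
Map the free product of two copies of $\pi_1(\calg,o)$ onto $H$, by $\gamma\mapsto\gamma$ on the first factor and $\gamma\mapsto\gamma^*$ on the second. Apply a non-trivial element in normal form to $v_2$, one syllable at a time. After each syllable from the first factor the vector lies in $\V$. After each syllable from the second factor it lies outside $\R v_2$. As $\V$ does not meet $\R v_2$, the element does not stabilize the line through $v_2=e_3$. In particular the map is injective. This proves (ii).
\end{proof}

\begin{remark}
If $S$ generates $\SL(3,\Z)$ then coset enumeration eventually confirms this. By Corollary~\ref{Consequences}, no computable function of $S$ bounds the time required. Nor is there a computable bound on the length of $t_{12}(1)$ as a word over $S$.
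\end{remark}

\begin{remark}
In Corollary~\ref{Consequences}~(a) the matrix is fixed and the subgroup varies. Our construction does not decide whether a single finitely generated subgroup of $\SL(3,\Z)$ can have undecidable membership problem. We have made no attempt to minimize the number of generators.
\end{remark}

\end{document}
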